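# Fully Dynamic Brooks' Theorem in Constant Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a fully dynamic algorithm that colors a graph of maximum degree at most $\Delta$ with $\Delta$ colors, for every $\Delta\ge3$, in $O(1)$ expected amortized time per edge update. The constant depends on neither $\Delta$ nor the number of vertices. The coloring is explicit and always proper. An extra color appears only on components that are $(\Delta+1)$-cliques, where it is unavoidable. Constant update time was previously known only with $\Delta+1$ colors. As in those results, the updates are oblivious to the algorithm's coins.

Our starting point is the tolerant decomposition recently introduced for dynamic correlation clustering. We keep a clustering that may be wrong almost everywhere and repair it only where the coloring needs it, using its correlation clustering cost as the budget. This removes the near-cliques in which an oblivious adversary can force frequent recoloring. The remaining graph is colored by passing conflicts down to a small random subgraph, where local search resolves them.

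## 1 Introduction

Vertex coloring asks for an assignment of colors in which adjacent vertices differ. A graph of maximum degree $\Delta$ can be colored greedily with $\Delta+1$ colors. Brooks' theorem [Bro41] says that for $\Delta\ge3$ the last color is needed only if some component is a clique on $\Delta+1$ vertices. Saving this color is a standard test of whether a model of computation can go beyond greedy algorithms. It has been achieved in distributed computing [PS95, GHKM18, FHM23, BBN26] and in graph streams [AKM23].

In the *dynamic setting*, edges are inserted and deleted, and a proper coloring must be available after every update. With $\Delta+1$ colors and an oblivious adversary, [BCHN18] obtained $O(\log\Delta)$ expected amortized update time, which [BGK+22] and [HP20] improved to $O(1)$. Against adaptive adversaries, a recent sequence of papers reached $\widetilde O(\sqrt n)$ [BRW25, FH25, AY26b, GH26]. Fewer colors can be maintained on triangle-free graphs [AY26a, HMR+26].

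**Coloring with $\Delta$ colors.** These $(\Delta+1)$-coloring algorithms rely on every vertex having a free color. With $\Delta$ colors this fails, and repairing one vertex can require changes at logarithmic distance [PS95]. To our knowledge, no dynamic $\Delta$-coloring algorithm for general graphs has been published. For bounded $\Delta$ one can simulate a distributed algorithm around each update. But such algorithms need $\Omega(\log\log n)$ rounds [BFH+16], so direct simulation gives polylogarithmic time at best.

Henzinger and Peng [HP20] also identified $\Delta$ colors as a boundary for constant update time, by proving an $\Omega(\log n)$ lower bound for dynamically deciding $\Delta$-colorability. That problem includes the case $\Delta=2$, which Brooks' theorem treats separately. This leaves the following question.

> *For $\Delta\ge 3$, can the coloring promised by Brooks' theorem be maintained as efficiently as a $(\Delta+1)$-coloring?*

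### 1.1 Our Contributions

We show that it can.

**Theorem 1.** *There is a randomized algorithm with the following guarantee. Let $\Delta\ge3$, and fix any sequence of $T$ edge insertions and deletions on an initially empty $n$-vertex graph whose maximum degree never exceeds $\Delta$. After every update, the algorithm holds a proper coloring in which one vertex of each $(\Delta+1)$-clique has color $\Delta+1$ and all other vertices have colors in $\{1,\dots,\Delta\}$. Its expected total running time is $O(n+T)$, with an absolute hidden constant.*

The bound is optimal. The algorithm also decides $\Delta$-colorability at all times, so the lower bound of [HP20] is confined to $\Delta=2$. The hidden constant is very large, and we claim nothing about adaptive adversaries or worst-case update time.

The main idea we borrow is from Braverman, Dharangutte, Fan, Wang, Xie and Zhou [BDF+26], who study correlation clustering under vertex updates. They show that an exact sparse-dense decomposition is too expensive to maintain. Instead they tolerate every error that does not harm the objective, refresh clusters lazily, and pay from budgets left by earlier updates. We apply this principle to coloring, where the tolerated errors and the budget are different.

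The proof has three parts:

1. a black-box reduction, through a tolerant decomposition, to graphs without large classes of twins (Section 4);
2. a reduction to a small *kernel*, which grows locally wherever a random sample fails (Section 5);
3. a repair procedure for the kernel, whose search radius has a doubly exponential tail (Sections 6 and 7).

Several other ingredients come from earlier work.

- Drawing a random color held by at most one lower-priority neighbor is from [BCHN18], and static random priorities are from [HP20]. Both [HP20] and [BGK+22] recolor the endpoint that was colored last.
- Searching for a degree-choosable subgraph, or for a vertex with two deliberately equal-colored neighbors, follows [PS95, GHKM18].
- Merging non-adjacent vertices and adding artificial edges around near-cliques appear in [MR14], with related constructions in [AKM23, FHM23].
- Storing a clustering through its disagreements is used in [CCL+26].

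## 2 Technical Overview

Against an oblivious adversary, a vertex with a random color conflicts with a new neighbor with probability about $1/\Delta$. We could then afford $O(\Delta)$ time per conflict. With only $\Delta$ colors, however, some conflicts are certain, and some have no nearby fix.

### 2.1 Our framework: a tolerant decomposition

**The moving non-edge.** Take a $(\Delta+1)$-clique with one edge $ab$ missing. Every $\Delta$-coloring gives $a$ and $b$ the same color. The adversary can delete another edge and insert $ab$, forcing a recoloring every two updates. This attack needs most of the near-clique to have identical closed neighborhoods. We call such a near-clique a *pocket*.

**Why exact maintenance is too expensive.** To answer the attack in constant time, we want lists of the missing and outgoing edges of each pocket. Building them takes $\Theta(\Delta^2)$ time, but far fewer updates can destroy a pocket and restore it.

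**Paying with the clustering cost.** We therefore never dismantle a cluster just because it has become wrong. When a pocket appears, we move only those vertices that the stale clustering has misplaced. This lowers the correlation clustering cost by $\Omega(\Delta)$ per moved vertex, while an update raises that cost by at most one. With the lists available, we rewire each pocket so that it disappears.

### 2.2 Coloring a pocket-free graph

**Levels and the kernel.** Vertices receive random geometric levels. A vertex in conflict draws a random color, possibly taking it from one deeper neighbor, which then does the same. The chain ends at the latest in the *kernel*, a subgraph of typical degree $\operatorname{polylog}\Delta$. Updates rarely touch the kernel, so work there may be slow.

**Repairs.** An uncolored kernel vertex searches for a ball that can be recolored from scratch. Two adjacent vertices that look alike in the kernel but differ outside it provide such a ball, once we add a few artificial edges. If the search finds nothing of this kind, the kernel branches like a tree. It then soon meets a vertex with two neighbors that we have given the same color.

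**Putting everything together.** Our samples have size $\operatorname{polylog}\Delta$ and sometimes fail. We tolerate a failure by moving the affected neighborhood into the kernel. This keeps the coloring correct, and failures are rare enough to cost $O(1)$ in expectation.

## 3 Preliminaries

**Notation.** We write $N(u)$ for the neighborhood of $u$, $N[u]=N(u)\cup\{u\}$, and $[\Delta]=\{1,\dots,\Delta\}$. Vertices $u,w$ are *twins* if $N[u]=N[w]$. A color in $[\Delta]$ is *free* at $u$ if no neighbor has it.

### 3.1 The Model

The bound $\Delta<n$ is known, and the update sequence is fixed before the algorithm draws its coins. Colors are stored in an array. We use a word RAM whose words hold vertex names and time stamps. Dictionary operations count as unit cost. They take expected amortized $O(1)$ time by dynamic perfect hashing [DKM+94], which uses its own coins.

### 3.2 Standard Tools

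A *Gallai tree* is a connected graph in which every block is a clique or an odd cycle.

**Proposition 3.1** ([Bor77, ERT79]). *Let $\Gamma$ be connected and not a Gallai tree. If every vertex has a list of colors at least as long as its degree, then $\Gamma$ has a proper coloring from the lists. It can be found in polynomial time.*

The usual proof is an algorithm. Color greedily towards a block that is neither a clique nor an odd cycle. Inside that block, a surplus color or two different adjacent lists allow a greedy completion. Otherwise Brooks' theorem applies.

We use the following elementary facts. Connected induced subgraphs of Gallai trees are Gallai trees. In a Gallai tree, a vertex of degree at least three whose neighborhood is not a clique is a cut vertex.

Given a root and a cut vertex $y$ other than the root, let $D(y)$ be the set of vertices that $y$ separates from the root, and let $D[y]=D(y)\cup\{y\}$. Then $D(y)$ contains a neighbor of $y$, and all neighbors of $D(y)$ lie in $D[y]$. For cut vertices $y,y'$:

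- if $y'\in D(y)$, then $D[y']\subseteq D(y)$;
- if each is reachable from the root while avoiding the other, then $D[y]\cap D[y']=\emptyset$.

## 4 Coloring with a Tolerant Decomposition

**Definition 1 (Pocket).** Let $K$ be a set of $\Delta+1$ vertices. Its *core* is $\{u\in K:N[u]=K\}$, and its *rim* is the rest of $K$. We call $K$ a *pocket* if its rim has size at most $\Delta/50$, and a *loose pocket* if its rim has size at most $\Delta/25$.

A $(\Delta+1)$-clique is a pocket with an empty rim. This section proves the following reduction.

**Theorem 2.** *The $T$ updates of $G$ can be translated online into an expected $O(T)$ updates of a graph $G^\circ$ that is always pocket-free and has maximum degree at most $\Delta$. Any maintained $\Delta$-coloring of $G^\circ$ can be translated into a coloring of $G$ as in Theorem 1. The updates of $G^\circ$ do not depend on its coloring. The expected overhead is $O(n+T)$, plus $O(1)$ per color change.*

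**Lemma 4.1.** *Let $K$ be a loose pocket with rim size $m$.*

1. *Each vertex of $K$ has at most $m$ non-neighbors in $K$ and at most $m$ neighbors outside $K$. Each vertex outside $K$ has at most $m$ neighbors in $K$.*
2. *Each rim vertex has a non-neighbor in the rim.*
3. *$K$ is disjoint from every other loose pocket.*

*Moreover, every spanning subgraph of a pocket-free graph is pocket-free.*

*Proof.* Core vertices are adjacent to the rest of $K$ and to nothing else. By the degree bound, a vertex with $j$ non-neighbors in $K$ has at most $j$ neighbors outside. This gives (1) and (2).

If $u$ lies in two loose pockets, then $N[u]$ contains both cores. Each core has more than $(\Delta+1)/2$ vertices, so the cores meet and the pockets coincide.

Finally, a core vertex in a subgraph has degree $\Delta$, so it has the same neighborhood in the whole graph. ∎

### 4.1 Maintaining the decomposition

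**Definition 2 (Tolerant decomposition).** A *tolerant decomposition* is a partition of the vertices into clusters of size at most $\Delta+1$, some of them *active*. Every pocket must be an active cluster, and every active cluster must be a loose pocket. Nothing else is required of inactive clusters.

A *disagreement* is an edge between clusters or a non-edge inside a cluster. Each vertex stores its disagreements, and each cluster stores its members that have one. For a cluster of size $\Delta+1$, these members are exactly the rim. Initially all clusters are singletons.

Each vertex has a random label of $\lceil5\log n\rceil$ bits. The *fingerprint* of $u$ is the XOR of the labels in $N[u]$, and a dictionary counts the vertices with each fingerprint. To *carve* a set $K$ is to remove its vertices from their clusters and make $K$ a cluster.

> **Algorithm 1: updating the decomposition after an update of $xy$.**
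>
> 1. Update the disagreements and fingerprints of $x$ and $y$.
> 2. Deactivate the cluster of $x$ or $y$ if it is active and no longer a loose pocket.
> 3. For $u\in\{x,y\}$, suppose that $u$ has degree $\Delta$, its cluster is inactive, and at least $\Delta+1-\Delta/50$ vertices have its fingerprint. Then carve $N[u]$. If it is a pocket, activate it. Otherwise undo the carving.

**Lemma 4.2.** *Let $|K|=\Delta+1$, let $C$ be a cluster with the largest intersection with $K$, and let $j=|K\setminus C|$. Carving $K$ takes $O((j+1)\Delta)$ time. If $K$ is a pocket, the number of disagreements falls by at least $j\Delta/8$.*

*Proof.* We find $C$ by scanning $K$. Since $|C|\le|K|$, we have $|C\setminus K|\le j$. Every pair that changes between being together and being apart contains a vertex of $C\triangle K$. Each such vertex is in $O(\Delta)$ changed pairs, which gives the time bound.

Each vertex of $K\setminus C$ was apart from at least half of $K$, so at least $j\Delta/4$ pairs change. A changed pair ends as a disagreement only if it is a non-edge in $K$ or an edge leaving $K$. By Lemma 4.1 there are at most $2mj+mj$ such pairs, where $m\le\Delta/50$ is the rim size. The other changed pairs stop being disagreements. The decrease is therefore at least $j\Delta/4-6mj\ge j\Delta/8$. ∎

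**Lemma 4.3.** *Algorithm 1 maintains a tolerant decomposition, makes $O(T/\Delta)$ activations, and takes expected time $O(n+T)$.*

*Proof.* A set $K$ becomes a pocket only when an endpoint $u$ joins its core. If the cluster of $u$ is active, it equals $K$ by Lemma 4.1(3). Otherwise Step 3 carves $K$, and no active cluster is disturbed.

Between activation and deactivation, a rim grows by more than $\Delta/50$. This takes more than $\Delta/100$ updates incident to the cluster, and each update is incident to at most two active clusters. The clusters still active at the end are disjoint and contain at least $\Delta$ edges each. So there are $O(T/\Delta)$ activations.

An update creates at most one disagreement. By Lemma 4.2, successful carvings therefore take $O(T)$ time in total. An undone carving takes $O(\Delta^2)$ time. It requires the fingerprint of an endpoint to equal that of a non-twin, which has probability $O(n^{-4})$ per update. ∎

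### 4.2 Removing the pockets

For each active cluster $K$, choose a *delegate* $t$ uniformly from the core. If the rim is nonempty, also choose a *lead* $a$ uniformly from the rim, and a non-neighbor $b\in K$ of $a$.

Choose $t$ again when an update is incident to $t$. Choose $(a,b)$ again when an update is incident to $a$, or when the rim stops being empty. Between these events, $t$ stays in the core and $ab$ stays a non-edge in the rim.

The graph $G^\circ$ is obtained from $G$ by making two changes for every active $K$:

- delete the edges from $t$ to the other core vertices;
- for every edge that leaves $K$ at $a$ or $b$, move that endpoint to $t$.

Parallel edges are merged, and we keep their multiplicities.

**Lemma 4.4.** *$G^\circ$ is pocket-free and has maximum degree at most $\Delta$. A $\Delta$-coloring $\psi$ of $G^\circ$ yields a coloring of $G$ as in Theorem 1.*

*Proof.* A delegate has degree at most $3\Delta/25$, and no other degree grows. Suppose $K'$ is a pocket of $G^\circ$. All its vertices have degree at least $49\Delta/50$, so it contains no delegate. Edges of $G^\circ$ that avoid delegates are edges of $G$, so the core vertices of $K'$ have the same $\Delta$ neighbors in $G$. Thus $K'$ is a pocket of $G$ and contains a delegate, a contradiction.

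For the coloring, give $a$ and $b$ the color $\psi(t)$ in each active cluster. Keep $\psi$ on the other rim vertices and outside the active clusters. Every edge between two of these vertices corresponds to an edge of $G^\circ$ with the same colors at its ends, because $t$ is adjacent to the whole rim.

A rim of size $m>0$ now uses at most $m-1$ colors. This leaves distinct colors for the $\Delta+1-m$ core vertices, which have no neighbors outside $K$. If $m=0$, then $K$ is a clique and we use color $\Delta+1$ once. ∎

To maintain this coloring, each active cluster stores how often each color occurs on its rim, the core vertex holding each color, and a list of unused colors. Activation and deactivation take $O(\Delta)$ time. Any change on the rim is handled by recoloring $O(1)$ core vertices.

*Proof of Theorem 2.* It remains to bound the changes to $G^\circ$. An update causes $O(1)$ changes, apart from activations, deactivations and new choices. Each activation or deactivation causes $O(\Delta)$ changes, for $O(T)$ in total.

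The *size* of a choice is the size of the core or rim from which it is drawn. By Lemma 4.1, a choice of size $s$ costs $O(s)$ changes and time. Dropping the pair when a rim becomes empty costs $O(1)$. Let $S$ be the total size of all choices. Those made at activation, or when a rim stops being empty, contribute $O(T)$.

Every other choice replaces an earlier one, of size $s$ say, after $j$ updates incident to $K$. Its own size is at most $s+2j$. Call the replacement *early* if $j\le s/4$. The next $\lfloor s/4\rfloor$ updates incident to $K$ are fixed in advance and have at most $s/2$ endpoints. So each choice is replaced early with probability at most $1/2$. If the replacement is not early, then $s<4j$. The values $j$ sum to $O(T)$, so $\mathbb E S\le O(T)+\mathbb E S/2$. Hence $\mathbb E S=O(T)$.

For each update of $G$, we apply the deletions to $G^\circ$ before the insertions. Each intermediate graph is then a subgraph of the old or the new $G^\circ$, so it is pocket-free and respects the degree bound. ∎

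## 5 The Algorithm

From now on $G$ is pocket-free. In particular, it has no $(\Delta+1)$-clique, and every vertex of degree $\Delta$ has more than $\Delta/50$ neighbors that are not its twins. Let $\Delta_0$ be a sufficiently large absolute constant.

### 5.1 Levels and the kernel

Suppose $\Delta\ge\Delta_0$. Put $\Lambda=\lceil\log^3\Delta\rceil$ and $k=\Lambda^4$, and choose $L$ with $k\le2^{-L}\Delta<2k$.

Each vertex independently receives a permanent *level* $\ell(u)\in\{1,\dots,L+1\}$, with $\Pr[\ell(u)>i]=2^{-i}$ for $i\le L$. Let $B_0$ be the set of vertices of level $L+1$. Independently subsample $B_0$ to a permanent set $R$, with $\Pr[u\in R]=\Lambda/\Delta$. Let $g(u)$ be the number of neighbors of $u$ of level greater than $\ell(u)$.

**Definition 3 (Links).** A *link* is an ordered pair $(v,w)$ of adjacent vertices of $R$, both of degree $\Delta$, such that $N[v]\triangle N[w]$ is nonempty and disjoint from $B_0$. Its *pivot* $x$ is the vertex of least level in $N[v]\setminus N[w]$, with ties broken by name. Its *virtual edges* join $x$ to every vertex of $N[w]\setminus N[v]$.

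The two differences have equal size. Let $\nu(u)$ count the virtual edges at $u$, with multiplicity. Put $s_i=\lceil2^{-i}\Delta/8\rceil$.

**Definition 4 (Kernel).** A vertex $u$ is *bad* if one of the following holds:

- $u\notin B_0$ and $\Delta-\deg(u)+g(u)/2-\nu(u)-1<s_{\ell(u)}$;
- $\deg(u)=\Delta$ and $u$ has fewer than four neighbors in $R$;
- $\deg(u)=\Delta$, $u\in R$, and fewer than four of its neighbors in $R$ are non-twins of $u$.

Let $B$ consist of $B_0$, the bad vertices, and their neighbors. The *kernel* is $H=G[B]$. Vertices outside $B$ are *high*.

If $\Delta<\Delta_0$, we instead set $B_0=V$ and $R=\emptyset$, and declare every vertex bad. Then $H=G$.

A *gadget* is a link $(v,w)$ for which $N[v]\triangle N[w]$ is disjoint from $B$. A *source* is an end of a gadget, or a vertex of $B$ whose degree in $G$ is less than $\Delta$. A vertex of $B$ is *branching* if it has at least three neighbors in $H$ and they do not form a clique.

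### 5.2 Anchors and marks

Distances in this subsection are measured in $H$. We keep a maximal set of *anchors* in $B$ at pairwise distance more than $30$. An anchor is *plain* if its ball of radius $10$ induces a Gallai tree and contains no source.

A *triad* of an anchor $z$ is a triple $(p;a,a')$, where $p\in N_H[z]$ and $a,a'$ are non-adjacent vertices of $N_H(p)$. When a plain anchor is created, it picks one of its triads uniformly at random and *marks* $a$ and $a'$. A triad exists by Lemma 6.2 below.

Let $M$ be the set of marks. Marks lie within distance two of their anchor, so $M$ is independent and contains no source. An unmarked vertex of $B$ with two marked neighbors is *spare*.

**Definition 5 (Good ball).** For $v\in B\setminus M$, let $U_r(v)$ be the ball of radius $r$ around $v$ in $H-M$. It is *good* if it does not induce a Gallai tree, or if it contains a spare vertex, a vertex of $G$-degree less than $\Delta$, or both ends of a gadget. Let $r(v)$ be the least $r$ for which $U_r(v)$ is good. For other vertices put $r(v)=0$.

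Goodness is preserved as $r$ grows, and it does not depend on the coloring.

### 5.3 The main algorithm

We maintain the following.

**Invariant.** *The coloring $\psi:V\to[\Delta]$ is proper. Marks have color $1$, and high vertices do not. Virtual edges between high vertices are not monochromatic.*

Initially, in the empty graph, vertices of $B$ have color $1$ and are anchors. High vertices draw uniform colors from $\{2,\dots,\Delta\}$, in order of name.

> **Algorithm 2: Draw$(u)$, for an uncolored high vertex of level $i$.**
>
> A color other than $1$ is *eligible* if no virtual neighbor of $u$ has it, no neighbor of level at most $i$ has it, and at most one other neighbor has it. List $s_i$ eligible colors and give $u$ a uniformly random one. If a neighbor has that color, uncolor it.

The number of eligible colors is at least
$$\Delta-1-\nu(u)-(\deg(u)-g(u))-g(u)/2.$$
This is at least $s_i$, since $u$ is not bad.

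> **Algorithm 3: Repair$(v)$, for an uncolored vertex of $B\setminus M$.**
>
> Grow $U_r(v)$ until it is good. Uncolor it and recolor it using Lemma 6.1.

In an update, a vertex is *touched* if it is an endpoint lying in $B$, or if its membership in $B$, its neighborhood in $H$, or its status as a source changes.

> **Algorithm 4: processing an update.**
>
> 1. Recompute the virtual edges of all links with an end at an endpoint of the update. Update the bad vertices, $B$, $H$ and the sources. Uncolor the vertices that left $B$.
> 2. If an inserted edge is monochromatic and has an endpoint in $B$, uncolor that endpoint. Call the inserted edge and the recomputed virtual edges *probes*. For each probe whose ends are high and equally colored, uncolor the end that drew its color later. This is a *hit* on that end.
> 3. Delete the anchors within distance $30$ of a touched vertex, in the old or the new $H$. Then greedily add anchors among the vertices within distance $60$ of a touched vertex, in either graph. Give every new mark color $1$, and uncolor its neighbors of color $1$.
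> 4. While some high vertex is uncolored, call Draw on it.
> 5. While some vertex is uncolored, call Repair on it.

Any path created or destroyed in $H$ passes through a touched vertex. Step 3 therefore keeps the anchors separated and maximal, and it leaves the radius-$10$ ball of every surviving anchor unchanged.

**Data structures.** Each vertex $u$ keeps lists of its virtual neighbors, its neighbors in $R$, its neighbors in $B$, and its neighbors of level at least $\ell(u)$. It also keeps the counters needed for Definition 4.

In addition, $u$ stores the multiset of colors on its neighbors of level at most $\ell(u)$, and a permutation of $[\Delta]$ that lists those colors first. Only entries differing from the identity are stored. Each change costs one swap, and absent colors can be listed in $O(1)$ time each.

Thus Draw$(u)$ takes $O(s_{\ell(u)}+g(u)+\nu(u))$ time, plus the time to report the new color to the neighbors of level at least $\ell(u)$. A vertex of $B_0$ can list its free colors directly and reports only to $B_0$. Vertices of $B\setminus B_0$ scan their neighborhoods.

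For each adjacent pair in $R$, we store both neighborhood differences and count their members in $B_0$ and in $B$. Creating or deleting an edge inside $R$ costs $O(\Delta)$. An update at a vertex of $R$ changes $O(1)$ entries for each existing pair containing it. When a vertex becomes or ceases to be bad, we update the affected structures by brute force in $\Delta^{O(1)}$ time.

## 6 Correctness of the Repairs

We first show that good balls can be recolored, and then that they exist.

**Lemma 6.1.** *Consider a proper partial coloring in which all high vertices and marks are colored as in the invariant. If a good ball $U$ is uncolored, the coloring can be extended to $U$.*

*Proof.* Each $u\in U$ has at least $\deg_{H[U]}(u)$ free colors. If $H[U]$ is not a Gallai tree, apply Proposition 3.1.

If $U$ contains a spare vertex or a vertex of degree less than $\Delta$, color $U$ greedily in order of decreasing distance from it. Every other vertex has an uncolored neighbor at its turn, and the last vertex always has a free color.

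Otherwise $U$ contains a gadget $(v,w)$. Color the rest of $U$ in order of decreasing distance from $\{v,w\}$. Both $v$ and $w$ now have a free color, so we can finish unless they have the same single free color.

In that case, the other neighbors of $v$ have distinct colors. Hence the color $\psi(x)$ of the pivot occurs on no common neighbor of $v$ and $w$. The virtual edges join high vertices, so $\psi(x)$ does not occur on $N[w]\setminus N[v]$ either. Thus $\psi(x)$ is free at $w$ but not at $v$, a contradiction. ∎

**Lemma 6.2.** *If $v\in B$ and $N_H[v]$ contains no source, then $v$ has at least three branching neighbors in $H$.*

*Proof.* Every vertex of $N_H[v]$ has $G$-degree $\Delta$. Each therefore has at least three neighbors in $H$: all its neighbors if it is bad, and four in $R$ otherwise.

Let $u\in N_H(v)$ be non-branching. Then $N_H[u]$ is a clique, so it is contained in $N_H[v]$. Also, $u$ is not bad, since otherwise $N[u]$ would be a $(\Delta+1)$-clique.

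Suppose $v$ has at most two branching neighbors, and take a non-branching one. It has four neighbors in $R$. Discarding $v$ and the branching neighbors of $v$ leaves a non-branching $u\in R\cap N_H(v)$.

This $u$ has four non-twin neighbors in $R$. In the same way, one of them is a non-branching $w\in N_H(v)$. The cliques $N_H[u]$ and $N_H[w]$ both contain $u$ and $w$, so they are equal. Hence $(u,w)$ is a gadget, a contradiction. ∎

The next lemma shows that marks cannot trap a search.

**Lemma 6.3.** *Let $c\in B\setminus M$, and suppose that neither $c$ nor any unmarked $H$-neighbor of $c$ is a source or spare. Let $u$ be any neighbor of $c$ in $H$. Then there are two branching vertices $f,f'\ne c$ with no marked neighbors, each reachable from $c$ by a path of length at most three in $H-M$ that avoids $u$ and the other.*

*Proof.* Sources are unmarked, so Lemma 6.2 gives two branching neighbors $y,y'\ne u$ of $c$. If no mark is within distance two of $c$, take these.

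Otherwise a plain anchor $z$ is within distance four of $c$. The radius-$5$ ball around $c$ in $H$ is then a Gallai tree with no source. It contains no marks other than those of the triad $(p;a,a')$ of $z$, and it contains $p$. Root it at $c$. The sets $D[y]$ and $D[y']$ are disjoint.

We claim that one of them has no mark. Suppose $a\in D[y]$ and $a'\in D[y']$. If $a=y$ and $a'=y'$, then $c$ is spare. Otherwise, by symmetry, let $a\in D(y)$, so that $p\in D[y]$. The only possible edge between $D[y]$ and $D[y']$ is $yy'$, so $p=y$. Then $y$ is a spare neighbor of $c$. Both cases contradict the hypothesis.

So assume that $D[y]$ has no mark, and take a neighbor $e\in D(y)$ of $y$. By Lemma 6.2, $e$ has two branching neighbors $f,f'\ne y$. They lie in $D(y)$, so all their neighbors lie in $D[y]$. Since $u\notin D[y]$, the paths $c,y,e,f$ and $c,y,e,f'$ are as required. ∎

**Lemma 6.4.** *If $U_r(v)$ is not good, then $|U_r(v)|\ge2^{\lfloor r/4\rfloor}$. In particular, $r(v)$ is finite.*

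*Proof.* Assume $r\ge4$, and root the Gallai tree $\Gamma=H[U_r(v)]$ at $v$. Distances are measured in $\Gamma$. No vertex within distance $r-1$ is a source or spare, because the other end of a gadget is also unmarked.

Call a vertex $f\ne v$ within distance $r-1$ a *gate* if it is branching and has no marked neighbor. Every gate is a cut vertex of $\Gamma$. Lemma 6.3 with $c=v$ gives two gates within distance three whose sets $D[\cdot]$ are disjoint.

Now let $u$ be a gate within distance $r-5$, and apply Lemma 6.3 to a neighbor $c\in D(u)$ of $u$. It gives two gates in $D(u)$, each at most four steps farther from $v$. Each is reachable from $v$ while avoiding the other, so their sets $D[\cdot]$ are disjoint. After $\lfloor r/4\rfloor$ rounds we have $2^{\lfloor r/4\rfloor}$ distinct gates. ∎

**Lemma 6.5.** *Algorithm 4 always terminates and restores the invariant.*

*Proof.* After Step 3, the partial coloring satisfies the invariant on all colored vertices, and all marks are colored. Draw preserves this, since it avoids color $1$ and the colors of virtual neighbors. It uncolors at most one vertex, of strictly greater level, so Step 4 terminates.

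At that point all uncolored vertices lie in $B\setminus M$. By Lemmas 6.1 and 6.4, each Repair colors at least one of them. It changes no high vertex or mark and leaves no new vertex uncolored. ∎

## 7 Analysis of Time Efficiency

We bound the repair radius, then the cost of sampling failures, and finally the cost of the draws.

Once the levels, $R$ and the update sequence are fixed, so are $H$, the sources, the anchors and the probes. At any fixed time, the plain anchors then hold independent uniform triads.

### 7.1 The radius of a repair

**Lemma 7.1.** *Fix the levels, $R$ and a time. Let $d\ge2$ bound the $H$-degrees within $H$-distance $r+30$ of $v$. Over the choice of triads,*
$$\Pr[r(v)>r]\le\exp\left(1-2^{r/4-12}/d^{37}\right).$$

*Proof.* The bound is trivial for $r<44$. Run a breadth-first search from $v$ in $H-M$, processing vertices up to depth $r-14$. Before processing $u$, reveal the choice of the anchor within $H$-distance three of $u$, if there is one. This determines which neighbors of $u$ are marked. If $v$ itself is marked, there is nothing to prove.

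Suppose an anchor $z$ is first revealed at some $u\ne v$. Then $u$ is at distance exactly three from $z$. We claim that, given everything revealed earlier, this *trial* makes $U_r(v)$ good with probability at least $d^{-3}$.

If $z$ is not plain, its radius-$11$ ball has no marks and lies in $U_r(v)$. So $U_r(v)$ is good with certainty.

If $z$ is plain, root its radius-$10$ ball at $z$, and let $P$ be a shortest path from $u$ to $z$. By Lemma 6.2, $z$ has two branching neighbors $y,y'$ not on $P$. There are two cases.

- If $y,y'$ are non-adjacent, consider the triad $(z;y,y')$.
- Otherwise consider $(y;y',e)$, where $e\in D(y)$ is a neighbor of $y$. The vertex $e$ is not adjacent to $y'$ and is not on $P$.

If $z$ picked this triad, then $P$, extended to $y$ in the second case, is an unmarked path to a spare vertex. There are at most $d^3$ triads, which proves the claim.

Next suppose $U_r(v)$ is not good. By Lemma 6.4, $|U_{r-44}(v)|\ge2^{r/4-12}$. From each vertex of this ball, follow a path of length at most $30$ towards an anchor, and stop at the first vertex within distance three of any anchor. This part of the path is unmarked, so the search reveals that anchor.

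Each revealed anchor accounts for at most $d^{34}$ starting vertices. The search thus reveals at least $N=2^{r/4-12}/d^{34}$ anchors, and all but at most one are failed trials. This has probability at most $(1-d^{-3})^{N-1}\le\exp(1-N/d^3)$. ∎

Taking $d=\Delta$ gives, for every constant $c$,
$$\mathbb E\big[\Delta^{c\,r(v)}\big]=\Delta^{O(\log\Delta)}. \tag{1}$$

A repair at $v$ takes $\Delta^{O(1+r(v))}$ time. For $\Delta<\Delta_0$, repairs start within distance $70$ of the update. So (1) already gives $O(1)$ expected time per update. We assume $\Delta\ge\Delta_0$ from here on.

### 7.2 The cost of sampling failures

Call $u$ *typical* if it is not bad, it has at most $4k$ neighbors in $B_0$, and the following holds when $\ell(u)=i\le L$: it has at most $4\cdot2^{-i}\Delta$ neighbors of level at least $i$, and $\nu(u)\le2^{-i}\Delta/16$.

**Lemma 7.2.** *In a fixed pocket-free graph, each vertex is typical with probability $1-e^{-\Omega(\Lambda)}$.*

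*Proof.* Condition on $\ell(u)=i$ and on whether $u\in R$. By Chernoff bounds and a union bound over $\Delta^{O(1)}$ sets, all of the following hold with the stated probability.

- The two upper bounds on the neighbors of $u$ hold.
- If $i\le L$, then $g(u)\ge2^{-i}\deg(u)-2^{-i}\Delta/4$.
- If $\deg(u)=\Delta$, then four non-twin neighbors of $u$ are in $R$. Their expected number is at least $\Lambda/50$.
- Every vertex of $N[u]$ has at most $2\Lambda$ neighbors in $R$.
- For $v\in N(u)$ and $w\in N(v)$, the set $N[v]\setminus N[w]$ meets $B_0$ if its size is at least $\Delta\Lambda/k$. It contains a vertex of level one if its size is at least $\Lambda$.

Then $u$ is the pivot of at most $4\Lambda^2$ links, and it receives a single virtual edge from each of at most $4\Lambda^2$ other links.

If $i=1$, this gives $\nu(u)\le4\Lambda^2(1+\Delta\Lambda/k)\le\Delta/32$. If $2\le i\le L$, then $u$ can be the pivot only of a set of size less than $\Lambda$, so $\nu(u)\le4\Lambda^2(1+\Lambda)\le k/16$. In both cases $\nu(u)\le 2^{-i}\Delta/16$.

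Finally, $\Delta-\deg(u)+g(u)/2\ge\frac38\cdot2^{-i}\Delta$. So $u$ is not bad. ∎

Choose $r_0=O(\log k)$ such that Lemma 7.1, with $d=4k$, gives $\Pr[r(v)>r_0]\le e^{1-\Lambda}$. Let $\rho=2L+200$. Measure distance from an update in whichever of the old and new graphs contains its edge.

An update is *ordinary* if both of the following hold:

- every vertex within distance $\rho$ is typical before and after the update;
- after the update, $r(v)\le r_0$ for every $v$ within distance $\rho/2$.

Otherwise it is *exceptional*. In every update, touched vertices lie within distance five, and repairs start within distance $L+70\le\rho/2$.

**Lemma 7.3.** *Each update is exceptional with probability $e^{-\Omega(\log^3\Delta)}$. The expected total time spent on exceptional updates is $O(T)$.*

*Proof.* There are $\Delta^{O(\log\Delta)}$ vertices within distance $\rho$. If all are typical, then $B$ agrees with $B_0$ within distance $\rho-1$. Lemma 7.1 then applies with $d=4k$ to every $v$ within distance $\rho/2$. A union bound with Lemma 7.2 gives the first statement.

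The time of any update is at most $Y=\sum_v\Delta^{O(1+r(v))}$, summed over the vertices within distance $\rho$. By (1), $\mathbb E Y^2=\Delta^{O(\log\Delta)}$. By Cauchy–Schwarz, the expectation of $Y$ times the indicator of an exceptional update is $O(1)$. ∎

### 7.3 Amortizing the draws

Give a draw at $u$ the *weight* $\omega(u)=2^{-\ell(u)/2}\Delta$, which is at least $\sqrt\Delta$. In an ordinary update, a draw takes $O(2^{-\ell(u)}\Delta)=O(\omega(u))$ time.

A repair in an ordinary update involves at most $(4k)^{r_0+1}$ vertices, all in $B_0$. It takes $k^{O(\log k)}\le\sqrt\Delta$ time. Each draw leads to at most one repair, which we charge to its weight.

All other kernel work in an ordinary update takes $k^{O(\log k)}$ time, and it occurs only if an endpoint is in $B_0$. That has probability at most $4k/\Delta$, so its expected cost is $O(1)$. Maintaining the neighborhood differences costs $O(\Lambda^2/\Delta)$ in expectation.

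It remains to bound the work on probes and the total weight $W$ of the draws after initialization. Let $\Pi$ be the sum of $2^{\ell(u)/2}$ over all ends $u\notin B_0$ of all probes.

**Lemma 7.4.** $\mathbb E\Pi=O(T)$.

*Proof.* Since $\mathbb E\,2^{\ell(u)/2}=O(1)$, inserted edges contribute $O(T)$.

An update recomputes links among at most $4\Delta$ ordered adjacent pairs. Consider a pair whose two differences have size $h$. It is a link with probability at most $(\Lambda/\Delta)^2e^{-hk/\Delta}$. Given that it is, the levels in the differences are independent and conditioned only to be at most $L$. The pivot has the least level in its difference.

The pair therefore contributes $O(h)\cdot(\Lambda/\Delta)^2e^{-hk/\Delta}=O(\Lambda^2/(k\Delta))$ in expectation. Summing over the pairs gives $O(\Lambda^2/k)=O(1)$ per update. ∎

This also bounds the time for creating, checking and later deleting virtual edges.

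**Lemma 7.5.** $\mathbb E W=O(T)$.

*Proof.* Draws form chains of strictly increasing level. A chain starting at $u$ has total weight at most $4\omega(u)$. Each chain starts at a hit or at a vertex leaving $B$. The latter happens only in exceptional updates, to $\Delta^{O(1)}$ vertices each time. By Lemma 7.3, those chains have expected total weight $O(T)$.

Condition on the levels and $R$, which fixes the sequence of probes. Assign each hit on $u$ to the latest draw at $u$, and give it weight $\omega(u)$. Each draw receives at most one hit.

Suppose the hit comes from the probe $uu'$. Then $u'$ is high, and its latest draw came earlier. It has kept its color since that draw, because a vertex that returns from $B$ draws again. So $u$ drew the color that $u'$ already had at that moment. We distinguish three cases, writing $i=\ell(u)$.

- **Initial draws.** If $u$ is an end of $q$ probes in total, its initial draw is hit with probability at most $q/(\Delta-1)$. These hits have expected weight at most $2\Pi$.
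- **Early hits.** Call a hit on a later draw *early* if it comes from one of the next $\lfloor s_i/8\rfloor$ probes at $u$. Just before the draw, the other ends of these probes hold at most $s_i/8$ colors. The draw is uniform among $s_i$ colors, so it is hit early with probability at most $1/8$. Early hits have expected weight at most $\mathbb E W/8$.
- **Late hits.** Every other hit follows at least $s_i/8$ probes at $u$ since the draw. Charge each of them $8\omega(u)/s_i\le64\cdot2^{i/2}$. Late hits have total weight at most $64\Pi$.

Removing the conditioning gives
$$\mathbb E W\le4\left(\mathbb E W/8+66\,\mathbb E\Pi\right)+O(T).$$
Since $W$ is bounded, Lemma 7.4 finishes the proof. ∎

**Finalizing the proof of Theorem 1.** Initialization takes $O(n)$ time. By Lemmas 6.5, 7.3, 7.4 and 7.5, Algorithm 4 maintains a $\Delta$-coloring of a pocket-free graph in expected time $O(n+T)$. Run it, with independent coins, on the graph $G^\circ$ of Theorem 2. The updates of $G^\circ$ are oblivious to those coins, and their expected number is $O(T)$. Theorem 2 then gives the required coloring of $G$ in expected total time $O(n+T)$. ∎

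## AI Disclosure

This manuscript, including its proofs, was produced by an AI system. It has not been independently refereed.
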